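\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}

\title{On fibering a closed hyperbolic $4$-manifold over a surface with nodal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a closed real hyperbolic $4$-manifold which is a surface bundle over the torus away from finitely many nodal fibers. That is, it admits an achiral Lefschetz fibration.
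\end{abstract}

\section{Introduction}

Every closed hyperbolic $3$-manifold is finitely covered by a surface bundle over the circle \cite{Agol2}. A closed hyperbolic $4$-manifold has positive Euler characteristic and so cannot fiber over the circle. The natural substitute is a fibration by surfaces over a surface, which leads to the following long-standing problem; see \cite{KL,Reid} and, for the second part, \cite{MarSurvey}.

\begin{ques}\label{ques:main}
Is some closed hyperbolic $4$-manifold a surface bundle over a surface? Failing that, can one be fibered over a surface if finitely many nodal fibers are allowed?
\end{ques}

Here and below, hyperbolic means of constant curvature $-1$. One way to approach Question \ref{ques:main} is to start with a bundle and remove the obstructions to hyperbolicity one at a time. Kent--Leininger \cite{KL} constructed the first atoroidal surface bundles over surfaces, and Lafont--Miller--Ruffoni \cite{LMR} showed that infinitely many of them have signature zero, as a hyperbolic manifold must. None of these bundles is known to be hyperbolic.

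The opposite approach is to start with a hyperbolic manifold and make the singularities of a map on it as mild as possible. So far this has been carried out for maps to the circle. Battista--Martelli \cite{BM} found hyperbolic $4$-manifolds, including closed ones, with a \emph{perfect} circle-valued Morse function, meaning one whose critical points all have index $2$. Italiano--Martelli--Migliorini \cite{IMM} found cusped hyperbolic $5$-manifolds that fiber. The goal of this paper is to carry out the second approach for maps to a surface.

A \emph{node} of a map from a $4$-manifold to a surface is a point near which the map is $(z_1,z_2)\mapsto z_1^2+z_2^2$ in some smooth complex-valued coordinates. An \emph{achiral Lefschetz fibration} is a smooth surjection whose only critical points are nodes. The word achiral records that the coordinates need not respect orientations.

\begin{thm}\label{thm:main}
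There is a closed orientable hyperbolic $4$-manifold $M$ that admits an achiral Lefschetz fibration $M\to T^2$ with connected fibers. One can take $M=\Hy^4/[W,W]$, where $W$ is the reflection group of the right-angled $120$-cell.
\end{thm}

To our knowledge, no closed hyperbolic $4$-manifold was previously known to map to a surface with only finitely many critical points. The fibration passes to finite covers and has the following consequences.

\begin{thm}\label{thm:consequences}
Every closed hyperbolic $4$-manifold commensurable with $\Hy^4/W$ has a finite cover $M'$ with the following properties.
\begin{enumerate}[(1)]
\item There is an achiral Lefschetz fibration $M'\to T^2$ with connected regular fiber $S$ and exactly $\chi(M')$ nodes.
\item There is an exact sequence $\pi_1(S)\to\pi_1(M')\to\Z^2\to1$. The image of $\pi_1(S)$ is not finitely presented.
\item There is a direct summand $\Z^2\subset H^1(M';\Z)$ in which every primitive class is represented by a perfect circle-valued Morse function. All these functions have the same critical points.
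\end{enumerate}
\end{thm}

By \cite{JKRT}, this applies for example to the Davis manifold \cite{Davis}.

We stress what is not proved here. The first part of Question \ref{ques:main} remains open: over a torus the nodes cannot be removed, since their number is the Euler characteristic. We also do not control the chirality of the nodes. If they were all compatible with one orientation, then $M$ would be symplectic \cite[Thm 10.2.18]{GS}, contrary to a conjecture of LeBrun \cite{LeBrun}. We refer to \cite{AL,LM1,LM2,Stover} for work on that conjecture. In particular, Stover \cite{Stover} and Lin--Martelli \cite{LM2} construct hyperbolic orbifolds whose underlying spaces are symplectic.

\medskip

We now describe the proof. We first present $M$ as a branched cover of a product of surfaces $\Sigma\times\Sigma$, by viewing the $120$-cell as a product of two decagons whose facets have been subdivided. This step was suggested by Martelli's discovery \cite{MarTori} of a cusped hyperbolic $4$-manifold that is the complement of some tori in a product of surfaces. Next we give $\Sigma$ a translation structure made of regular decagons and ten-pointed stars. If $\varphi$ is the corresponding complex-valued $1$-form, then $\pr_1^*\varphi+i\pr_2^*\varphi$ defines a singular foliation of $\Sigma\times\Sigma$ by surfaces. After a small correction, this foliation is transverse to most of the branch locus. Its pullback to $M$ is singular at isolated points and along a family of disjoint surfaces. We remove these surfaces by perturbing with cohomology classes that exist only on $M$.

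Fibering a branched cover by making the branch locus transverse to a fibration is an old idea. It underlies the Atiyah--Kodaira bundles and Thurston's fibration of a cover of the right-angled dodecahedron \cite{Sullivan}. Perturbing a degenerate form by classes that appear in a cover is in the spirit of Agol's criterion \cite{Agol1}.

\section{Background}\label{sec:background}

\subsection{Closed forms and nodes}

Let $\alpha$ be a closed $\C$-valued $1$-form on a $4$-manifold. Its \emph{rank} at a point is the rank of the real-linear map it defines from the tangent space to $\C$. A point is \emph{singular} if the rank is less than $2$, and is a \emph{node} of $\alpha$ if it is a node of a local primitive. We begin with a version of Tischler's argument \cite{Tischler}.

\begin{lem}\label{lem:tischler}
If a closed connected orientable $4$-manifold $M$ carries a closed $\C$-valued $1$-form whose singular points are all nodes, then $M$ admits an achiral Lefschetz fibration over $T^2$ with connected fibers.
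\end{lem}

\begin{proof}
Represent a basis of $H^1(M;\R)$ by forms that vanish near the finitely many nodes. By adding a small complex combination of them, we make all periods lie in $\Q(i)$ without changing the singular set. The periods then form a discrete subgroup $L\subset\C$. Every nonzero real-linear projection of the form has only zeros of index $2$, so it is not exact. Hence $L$ is a lattice. Integration gives a map $M\to\C/L$ whose critical points are nodes. It is open, hence onto, and it is surjective on fundamental groups. For an achiral Lefschetz fibration with regular fiber $S$, the sequence
\begin{equation}\label{eqn:exact}
\pi_1(S)\to\pi_1(M)\to\pi_1(T^2)\to\pi_0(S)\to\pi_0(M)
\end{equation}
is exact \cite[Ch 8]{GS}. So $S$ is connected.
\end{proof}

The next two lemmas let us recognize nodes and remove singular surfaces.

\begin{lem}\label{lem:node}
Let $F$ be a smooth $\C$-valued function near $0\in\C^2$, and write $r=|(z_1,z_2)|$. Suppose that either
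\begin{enumerate}[(a)]
\item $F=z_1^4+z_2^4$, or
\item $F=A(z_1^2)+B(z_2^2)+O(r^3)$, where $A,B$ are real-linear automorphisms of $\C$.
\end{enumerate}
Then $F$ can be changed inside an arbitrarily small ball about $0$ so that its critical points in that ball are nine nodes in case (a), and one node in case (b).
\end{lem}

\begin{proof}
In case (a), add a small multiple of $z_1+z_2$, cut off in a spherical shell on which $F$ is a submersion. Then apply the holomorphic Morse lemma.

In case (b), choose smooth paths $A_\lambda,B_\lambda$ in $\mathrm{GL}_2(\R)$, $\lambda\in[0,1]$, which end at $A,B$ and each start at the identity or at complex conjugation. Put $Q_\lambda=A_\lambda(z_1^2)+B_\lambda(z_2^2)$. The smaller singular value of $dQ_\lambda$ is at least $cr$, for some $c>0$ independent of $\lambda$. Given small $r_0,\mu>0$, choose a function $\lambda(r)$ which is $0$ near $0$, is $1$ for $r\ge r_0$, and satisfies $|r\lambda'|\le\mu$. The differential of $Q_{\lambda(r)}+\lambda(r)(F-Q_1)$ differs from $(dQ_\lambda)|_{\lambda=\lambda(r)}$ by $O(\mu r+r^2)$. It is therefore surjective for $0<r\le r_0$. Near $0$ the new function is $Q_0$, which has a node.
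\end{proof}

\begin{lem}\label{lem:bott}
Let $(\tau,\nu)$ be a smooth map from a $4$-manifold to $\R^2$, and let $\beta=(\beta_\tau,\beta_\nu)$ be an $\R^2$-valued $1$-form. Let $\xi$ be a point on a smooth surface $R$. Suppose that $d\nu=0$ at all points of $R$, that the Hessian of $\nu$ normal to $R$ is nondegenerate at $\xi$, and that $d\tau\wedge\beta_\nu$ is nonzero on $T_\xi R$. Then $\xi$ has a neighborhood on which $(d\tau,d\nu)+s\beta$ has rank $2$ for all sufficiently small $s>0$.
\end{lem}

\begin{proof}
Otherwise there are $\xi_j\to\xi$, $s_j\to0^+$ and $\lambda_j\in\R$ such that
\[
d\nu+s_j\beta_\nu=\lambda_j(d\tau+s_j\beta_\tau)\quad\text{at }\xi_j .
\]
Use coordinates in which $R$ is a coordinate plane, and let $r_j$ be the distance from $\xi_j$ to $R$. At $\xi_j$, the tangential derivatives of $\nu$ are $O(r_j^2)$, and its normal gradient has size comparable to $r_j$. Evaluating on a tangential vector with $d\tau\neq0$ gives $\lambda_j=O(r_j^2+s_j)$. Evaluating on normal vectors then gives $r_j=O(r_j^2+s_j)$. So $r_j$ and $\lambda_j$ are $O(s_j)$. Now restrict to tangential vectors, divide by $s_j$, and pass to a subsequential limit. We find that $\beta_\nu$ is a multiple of $d\tau$ on $T_\xi R$, a contradiction.
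\end{proof}

\subsection{The right-angled 120-cell}\label{sec:120}

Let $W$ be the group generated by reflections in the facets of the regular right-angled $120$-cell in $\Hy^4$. Its commutator subgroup is torsion-free and preserves orientation. The closed manifold $\Hy^4/[W,W]$ is glued from $2^{120}$ copies of the $120$-cell, indexed by assignments of a sign to each facet. Two copies are glued along a facet when their indices differ only at that facet.

Throughout, $\zeta=e^{i\pi/5}$ and the indices $m,n$ lie in $\Z/10$. The facets of the $120$-cell correspond to the vertices of the $600$-cell, that is, to the elements of the binary icosahedral group \cite{Coxeter}. After a diagonal unitary change of coordinates in $\C^2$, these are
\[
c_m=(\zeta^{m-1/2},0),\qquad d_n=(0,\zeta^{n-1/2}),
\]
\[
r_{m,n}=(a_+\zeta^m,a_-\zeta^n)\ \ (m+n\text{ even}),\qquad w_{m,n}=(a_-\zeta^m,a_+\zeta^n)\ \ (m+n\text{ odd}),
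\]
where $a_\pm=\sqrt{(5\pm\sqrt5)/10}$. Call this set $V$. Two facets are adjacent when the inner product of the corresponding vectors is $\cos(\pi/5)$. With independent signs, the adjacencies are
\begin{equation}\label{eqn:adj}
\begin{aligned}
&c_m\sim c_{m\pm1}, && r_{m,n}\sim c_m,\ c_{m+1},\ r_{m,n\pm2},\ r_{m\pm1,n\pm1},\ w_{m\pm1,n},\ w_{m,n\pm1},\\
&d_n\sim d_{n\pm1}, && w_{m,n}\sim d_n,\ d_{n+1},\ w_{m\pm2,n},\ w_{m\pm1,n\pm1}.
\end{aligned}
\end{equation}
The $600$ vertices of the $120$-cell correspond to the sets of four pairwise adjacent facets.

We divide $V$ into twenty \emph{layers} of six elements. The \emph{black layer} $m$ consists of $c_m$ and the five $r_{m,n}$. The \emph{white layer} $n$ consists of $d_n$ and the five $w_{m,n}$. The map
\begin{equation}\label{eqn:swap}
(b,p)\mapsto(\zeta p,b)
\end{equation}
of $\C^2$ preserves $V$ and exchanges black and white layers.

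\section{Finding a branched cover of a product of surfaces}\label{sec:cover}

In this section we give a model of $\Hy^4/[W,W]$ in which it is visibly a branched cover.

Let $D=\{p\in\C:\re(\zeta^{-n}p)\le1\text{ for all }n\}$ be the regular decagon, and let $I_n$ be its side with midpoint $\zeta^n$. Set
\[
\Sigma=\{(p,t)\in\C\times\R^{10}: t_n^2=1-\re(\zeta^{-n}p)\text{ for all }n\}.
\]
This is a smooth closed surface. It is divided into $2^{10}$ \emph{tiles} by the signs of the $t_n$, and each tile projects homeomorphically to $D$. Let $\gamma_n=\{t_n=0\}$ be the multicurve lying over $I_n$.

Let $X=\Sigma\times\Sigma$, and write $(b,p)$ for its projection to $D\times D$. For a layer $\Lambda$, let $t_\Lambda$ be the function $t_m$ of the first factor if $\Lambda$ is the black layer $m$, and the function $t_n$ of the second factor if $\Lambda$ is the white layer $n$.

Let $\kappa_m$ be the affine function of $\im(\zeta^{-m}b)$ which equals $2$ at $I_{m-1}\cap I_m$ and $1$ at $I_m\cap I_{m+1}$. For $0<\delta\le1/10$, define affine functions $h_u$ on $D\times D$, for $u\in V$, by
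\[
h_{c_m}=\delta\kappa_m(b),\quad h_{r_{m,n}}=\re(\zeta^{-n}p),\qquad h_{d_n}=\delta\kappa_n(p),\quad h_{w_{m,n}}=\re(\zeta^{-m}b).
\]
These definitions respect the symmetry \eqref{eqn:swap}. Let $M\subset X\times\R^V$ be the set on which, for every layer $\Lambda$,
\begin{equation}\label{eqn:M}
\prod_{u\in\Lambda}x_u=t_\Lambda,\qquad x_u^2+h_u=x_v^2+h_v\quad\text{for all }u,v\in\Lambda,
\end{equation}
and let $f:M\to X$ be the projection. The common value of the $x_u^2+h_u$ is the unique solution $H\ge\max_{u\in\Lambda}h_u$ of $\prod_{u\in\Lambda}(H-h_u)=t_\Lambda^2$. Hence $x_u=0$ exactly when $t_\Lambda=0$ and $h_u$ is maximal in its layer.

\subsection{The branch locus}

For $b\in I_m$, let $G_m(b)\subset D$ be the set of $p$ at which the maximum of $h_u(b,p)$ over the black layer $m$ is attained more than once. This graph consists of a regular pentagon of inradius $\delta\kappa_m(b)$ centered at $0$, together with five radial \emph{spokes}. The spokes join the vertices of the pentagon to the points $\zeta^n$ with $m+n$ odd. The function $h_{c_m}$ is maximal inside the pentagon, and $h_{r_{m,n}}$ is maximal in the region between the spokes ending at $\zeta^{n\pm1}$.

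At the corner $b=I_m\cap I_{m+1}$, the pentagon of $G_m(b)$ has circumradius $\delta/\cos(\pi/5)<2\delta$. It therefore lies inside the pentagon of $G_{m+1}(b)$. The two graphs meet in exactly five points, where the spokes of $G_m(b)$ cross the edges of the outer pentagon at right angles.

The white layer $n$ has graphs of the same kind in the first factor, with spokes ending at the points $\zeta^m$ with $m+n$ even. A point $(b,p)$ lying on both a black and a white graph would be $(\zeta^m,\zeta^n)$ with $m+n$ both odd and even. So there are no such points.

\begin{lem}\label{lem:coords}
The set $M$ is a smooth closed $4$-manifold. More precisely, let $\xi\in M$ and $\sigma=\{u:x_u(\xi)=0\}$. For each layer $\Lambda$ meeting $\sigma$, choose $u_\Lambda\in\sigma\cap\Lambda$. Then the $|\sigma|$ functions $t_\Lambda$ and $h_u-h_{u_\Lambda}$, for $u\in\sigma\cap\Lambda\setminus\{u_\Lambda\}$, extend to coordinates on $X$ near $f(\xi)$. The $x_u$ with $u\in\sigma$, together with the added coordinates, are coordinates on $M$ near $\xi$. In them, $f$ is given by
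\begin{equation}\label{eqn:local}
t_\Lambda=e_\Lambda\prod_{u\in\sigma\cap\Lambda}x_u,\qquad h_u-h_{u_\Lambda}=x_{u_\Lambda}^2-x_u^2,
\end{equation}
where the $e_\Lambda$ are smooth and nowhere zero.
\end{lem}

\begin{proof}
The listed functions have independent differentials by the description above. Indeed, the edges at a vertex of a graph are pairwise transverse, consecutive graphs cross transversely, spokes meet $\partial D$ transversely away from its corners, and black and white graphs do not meet.

If $\Lambda$ misses $\sigma$, then $H$ is a simple root, so the $x_v$ with $v\in\Lambda$ are locally smooth functions on $X$. If $\Lambda$ meets $\sigma$, then $x_v=\pm(x_{u_\Lambda}^2+h_{u_\Lambda}-h_v)^{1/2}$ is smooth and nonzero for $v\in\Lambda\setminus\sigma$. Let $e_\Lambda$ be the product of these functions. Then $M$ is locally the subset of $X\times\R^\sigma$ cut out by \eqref{eqn:local}, and the implicit function theorem applies.
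\end{proof}

\begin{prop}\label{prop:diffeo}
For every $0<\delta\le1/10$, the manifold $M$ is diffeomorphic to $\Hy^4/[W,W]$.
\end{prop}

The proof is a comparison of face structures, which we give in Appendix \ref{appendix}.

Fix a black layer $m$, one of the ten edges $E$ of its graph, and a tile of the second factor. As the first coordinate runs along $\gamma_m$, the closed edge $E$ in that tile sweeps out a smooth compact surface with boundary in $X$, which we call a \emph{strip}. Parametrize $E$ by $y\in[0,1]$, so that the point with parameter $y$ lies a fraction $\sin^2(\pi y/2)$ of the way along $E$. Let $\partial$ be the vector field on the strip which keeps $y$ constant and projects to a fixed nowhere zero vector field on $\gamma_m$. White strips are defined in the same way.

The edge $E$ separates the regions of two elements $v,v'$ of its layer. The preimage of the strips of $E$ is the closed surface $\{x_v=x_{v'}=0\}\subset M$. Exactly five other functions $x_u$ vanish somewhere on this surface. For black layers they are as follows.
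\begin{equation}\label{eqn:links}
\begin{array}{c|c|c|c}
E & v,\ v' & \text{end facets} & \text{other facets}\\ \hline
\text{pentagon edge} & c_m,\ r_{m,n} & r_{m,n-2},\ r_{m,n+2} & c_{m+1},\ r_{m-1,n-1},\ r_{m-1,n+1}\\
\text{spoke} & r_{m,n-1},\ r_{m,n+1} & c_m,\ w_{m,n} & c_{m+1},\ r_{m-1,n},\ r_{m+1,n}
\end{array}
\end{equation}
The \emph{end facets} are those whose functions vanish at $y=0$ and $y=1$. The table for white layers follows from \eqref{eqn:swap}. We read off the following fact.

\begin{lem}\label{lem:ends}
The two end facets of an edge $E$ are not adjacent. No other edge, in any layer, has both of them among its five facets. \qed
\end{lem}

By Lemma \ref{lem:coords}, $f$ is a local diffeomorphism away from the preimages of the strips. Points of these preimages are of three kinds. At a \emph{triple point}, three of the $x_u$ in one layer vanish. At a \emph{crossing point}, two of the $x_u$ vanish in each of two consecutive layers; there are finitely many such points. At any other point, $f$ maps $\{x_v=x_{v'}=0\}$ locally diffeomorphically onto the surface $\{t_\Lambda=h_v-h_{v'}=0\}\subset X$.

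\section{Finding a closed form with isolated singularities}\label{sec:form}

We build the form in three stages: on $\Sigma$, on $X$, and finally on $M$.

\subsection{A translation structure on \texorpdfstring{$\Sigma$}{Sigma}}

In a tile of $\Sigma$, let $\eps_n\in\{\pm1\}$ be the product of the signs of the $t_j$ with $j\equiv n\pmod2$. Crossing the side $I_n$ changes $\eps_n$ and preserves $\eps_{n+1}$. Call the tile \emph{regular} if $\eps_0=\eps_1$, and a \emph{star} otherwise.

\begin{lem}\label{lem:flat}
There is a closed $\C$-valued $1$-form $\varphi$ on $\Sigma$ with the following properties.
\begin{enumerate}[(1)]
\item It has rank $2$ except at the centers of the stars.
\item Near the center of a tile, $\varphi=\eps_0\,dp$ if the tile is regular, and $\varphi=\eps_0\,d(\bar p^{\,4})$ if it is a star.
\item It maps each tangent line of $\gamma_n$ onto $i\zeta^n\R$.
\item In each tile, it maps the outward tangent vectors of the segment $(0,\zeta^n]$ to positive multiples of $\eps_n\zeta^n$.
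\end{enumerate}
\end{lem}

\begin{proof}
For each tile, build a flat disc from ten isosceles triangles with a common apex. The $n$th triangle has axis in the direction $\eps_n\zeta^n$, and its base is the vector $i\eps_{n+1}\zeta^n$. For a regular tile, take the apex angle to be $\pi/5$. The triangles then form a regular decagon, with corner angles $4\pi/5$. For a star, take the apex angle to be $4\pi/5$. Each axis is the previous one multiplied by $-\zeta=e^{-4\pi i/5}$, and the bases run clockwise, so the triangles again fit together. They form a disc with cone angle $8\pi$ at its center and corner angles $\pi/5$.

Glue these discs in the pattern of the tiles of $\Sigma$. Two discs glued along their $n$th sides have the same base vector and opposite axes there, so the gluing is by a translation. Around each corner lie two regular tiles and two stars, with total angle $2\pi$. We obtain a translation surface whose cone points are the centers of the stars.

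The sides and axes continue as straight lines through corners and midpoints, where they cross transversely. The corresponding curves in $\Sigma$ also continue smoothly and cross transversely. Near each center there is a conformal or anticonformal coordinate $p$ in which the $n$th axis is $\zeta^n\R_+$ and the translation form is as in (2). So we can define a diffeomorphism from $\Sigma$ to the translation surface, matching tiles, sides, axes, and the coordinates $p$ near the centers. Define it first near centers, corners and midpoints, then along sides and axes, and finally over the remaining discs. Let $\varphi$ be the pullback of the translation form.
\end{proof}

\subsection{A form on \texorpdfstring{$X$}{X} adapted to the strips}

Put $\alpha_0=\pr_1^*\varphi+i\pr_2^*\varphi$. To each layer $\Lambda$ we assign a real-linear functional on $\C$:
\[
\nu_\Lambda(z)=\re(\zeta^{-m}z)\ \text{ for the black layer }m,\qquad \nu_\Lambda(z)=\im(\zeta^{-n}z)\ \text{ for the white layer }n.
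\]
By Lemma \ref{lem:flat}(3), $\alpha_0$ maps the tangent lines of the multicurve $\{t_\Lambda=0\}$, in the appropriate factor, onto $\ker\nu_\Lambda$. The functionals of consecutive layers are linearly independent.

Define the \emph{slope} of a spoke to be the sign of $\nu_\Lambda\circ\alpha_0$ on its outward tangent vectors. By Lemma \ref{lem:flat}(4), the spoke of the black layer $m$ ending at $\zeta^n$ has the sign of
\[
-\eps_n\sin\big(\pi(n-m)/5\big),\qquad n-m=5,7,9,1,3.
\]
The spoke of the white layer $n$ ending at $\zeta^m$ has the sign of
\[
\eps_m\sin\big(\pi(m-n)/5\big),\qquad m-n=0,2,4,6,8.
\]
So in every layer and every tile, the five slopes in cyclic order are $0,+,+,-,-$, up to an overall sign. This pattern is the reason for our choice of $\varphi$.

Call three edges of each graph \emph{level}: the spoke of slope $0$, and the two pentagon edges that join spokes of equal slope. This does not depend on the tile. Each vertex of the pentagon lies on exactly one level edge. Passing from a layer to the next rotates the level spoke by $\pi/5$. Hence the pentagon edge crossed by a level spoke has an endpoint on the level spoke of the next layer, and so it is not level. It follows that strips of different level edges are disjoint.

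\begin{prop}\label{prop:onX}
For sufficiently small $\delta$, there is a closed $\C$-valued $1$-form $\alpha_1$ on $X$ such that:
\begin{enumerate}[(1)]
\item Its only singular points are the pairs of centers of stars. Near each, it is $d(z_1^4+z_2^4)$ in suitable complex-valued coordinates.
\item Its restriction to each non-level strip has rank $2$ everywhere.
\item On each level strip of a layer $\Lambda$, the restriction of $\nu_\Lambda\circ\alpha_1$ is zero and $\alpha_1(\partial)$ is nowhere zero.
\end{enumerate}
\end{prop}

\begin{proof}
The form $\alpha_0$ satisfies (1). We correct it near the pentagons of the black layers, writing $\nu_m$ for their functionals. The same correction with the factors exchanged handles the white layers. For small $\delta$ the two corrections have disjoint supports, and each is supported away from the strips of the other color.

Fix a tile of the second factor. Near its center, $i\varphi=d\Phi$, where $\Phi(p)$ is $i\eps_0p$ or $i\eps_0\bar p^{\,4}$. So $\Phi$ is homogeneous of degree $k\in\{1,4\}$. In the coordinate $q=p/\delta$, the graph $G_m(b)$ is a pentagon of inradius $\kappa_m(b)$ contained in $\{|q|<5/2\}$, together with five spokes, which we extend to infinite rays. Let $Z_m\subset\gamma_m\times\C$ be the union of these graphs. It does not depend on $\delta$. On each ray, $\nu_m\circ\Phi$ is $|q|^k$ times a constant whose sign is the slope.

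We first choose a smooth real function $\lambda_m$ on $\Sigma\times\C$ such that:
\begin{itemize}
\item $\lambda_m=\nu_m\circ\Phi$ for $|q|\ge3$;
\item $\lambda_m$ is constant on each of the three parts of $Z_m$ swept out by level edges;
\item $\lambda_m$ has nonzero derivative along every other edge, endpoints included.
\end{itemize}
To do so, fix a small $\mu>0$ and give each vertex of the pentagon the value $\mu$, $0$ or $-\mu$ according to the slope of its spoke. The two non-level edges at a vertex lie on opposite sides of the line containing the level edge. By the pattern of slopes, the function must increase along one of them and decrease along the other. So near the vertex we can use an affine function of $q/\kappa_m(b)$ which is constant along the level edge. Extend by constants along the level edges and monotonically along the others, and then extend off $Z_m$.

Next we choose a smooth function $\Theta:\Sigma\times\C\to\C$ with $\nu_m\circ\Theta=\lambda_m$ on $Z_m$ for every $m$. These conditions are affine. They can be satisfied locally, because a point lies on at most two of the $Z_m$, and then the two functionals are independent. A partition of unity gives a global solution. We may take $\Theta=\Phi$ outside a compact subset of $U\times\{|q|<4\}$, where $U$ is a small neighborhood of $\bigcup_m\gamma_m$.

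On $\Sigma\times\{|p|<4\delta\}$ we have $\alpha_0=\pr_1^*\varphi+\delta^k\,d\Phi(q)$. Replace this by
\[
\alpha_1=\pr_1^*\varphi+\delta^k\,d\Theta ,
\]
and do the same for every tile. Where $\alpha_1\ne\alpha_0$, the restriction of $\alpha_1$ to the first factor is $\varphi+O(\delta)$. This has rank $2$ for small $\delta$, which gives (1).

Along $\partial$, the point of the second factor moves at speed $O(\delta)$, and so $q$ moves at bounded speed. Hence, on every strip of the black layer $m$, the vector $\alpha_1(\partial)$ is within $O(\delta)$ of $\pr_1^*\varphi(\partial)$. The latter is a vector in $\ker\nu_m$ whose length is bounded below. Since $\nu_m\circ\alpha_1$ restricts to zero on level strips by construction, this gives (3).

Finally, $\alpha_1$ maps the tangent line of a non-level edge to a line whose angle with $\ker\nu_m$ is bounded below independently of $\delta$. For $|q|\le4$ this follows from the choice of $\lambda_m$ and compactness. For $|q|\ge4$ it follows from Lemma \ref{lem:flat}(4). Together with the estimate on $\alpha_1(\partial)$, this gives (2).
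\end{proof}

\subsection{The form on \texorpdfstring{$M$}{M}}

Fix $\delta$ and $\alpha_1$ as in Proposition \ref{prop:onX}. A \emph{central point} of $M$ is a preimage of a singular point of $\alpha_1$. No $x_u$ vanishes there. A \emph{level surface} is a component of the preimage of the strips of a level edge. Level surfaces are closed, embedded and pairwise disjoint, and every triple point lies on one of them.

\begin{lem}\label{lem:pullback}
The form $f^*\alpha_1$ has rank $2$ away from the central points, the crossing points and the level surfaces. Let $R$ be a level surface of the layer $\Lambda$, and let $\nu$ be a local primitive of $\nu_\Lambda\circ f^*\alpha_1$. Then $d\nu=0$ at all points of $R$, and the Hessian of $\nu$ normal to $R$ is nondegenerate away from crossing points.
\end{lem}

\begin{proof}
The first statement follows from Proposition \ref{prop:onX}(1),(2) and the last paragraph of Section \ref{sec:cover}.

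Let $R$ be a component of $\{x_v=x_{v'}=0\}$, and write $\nu=\bar\nu\circ f$. The function $\nu$ is constant on $R$. It is also invariant under $(x_v,x_{v'})\mapsto(-x_v,-x_{v'})$, since $f$ is. So $d\nu=0$ along $R$.

Consider a point of $R$ that is neither a triple point nor a crossing point. At its image, $d\bar\nu$ is nonzero and vanishes on the strip. So it is a nontrivial combination of $dt_\Lambda$ and $d(h_v-h_{v'})$. By \eqref{eqn:local}, the normal Hessian is a nontrivial combination of $x_vx_{v'}$ and $x_v^2-x_{v'}^2$, and is therefore nondegenerate.

At a triple point, let $x_u$ be the third vanishing coordinate of the layer. There $t_\Lambda$ vanishes to third order. So the quadratic part of $\nu$ in the variables $x_u,x_v,x_{v'}$ is
\[
a(x_u^2-x_v^2)+a'(x_u^2-x_{v'}^2)
\]
for some $a,a'\in\R$. Since $\nu$ is constant on $R$, we have $a+a'=0$. Since $\bar\nu$ has nonzero derivative along the non-level edges, we have $a\ne0$. The normal Hessian is thus a nonzero multiple of $x_v^2-x_{v'}^2$.
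\end{proof}

To apply Lemma \ref{lem:bott}, we need a closed form that restricts well to every level surface. Let $R$ be a level surface for the edge $E$, and let $u,u'$ be the end facets of $E$ at $y=0$ and $y=1$. On $R$, the functions $x_u^2$ and $x_{u'}^2$ are smooth positive multiples of $\sin^2(\pi y/2)$ and $\cos^2(\pi y/2)$. This follows from \eqref{eqn:local}, since the differences of the $h$'s and the squares of the $t$'s are affine along $E$. Hence $\sgn(x_u)\,y$ is a smooth coordinate on $R$ near $\{x_u=0\}$, and $\sgn(x_{u'})(1-y)$ is one near $\{x_{u'}=0\}$. It follows that
\[
\theta_R=\sgn(x_u)\sgn(x_{u'})\,dy
\]
extends to a smooth closed $1$-form on $R$. Away from crossing points, $\theta_R$ is nowhere zero, and $\partial$ lifts to a vector field spanning its kernel.

\begin{prop}\label{prop:beta}
There is a closed $\C$-valued $1$-form $\beta$ on $M$ such that:
\begin{enumerate}[(1)]
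\item $\beta$ vanishes near the central points;
\item near each crossing point, $\beta$ is the pullback by $f$ of a locally defined closed form;
\item $\nu_\Lambda\circ\beta$ restricts to $\theta_R$ on each level surface $R$ of each layer $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi:\R\to[-1,1]$ be a smooth odd function which agrees with $\sgn$ outside a very small interval about $0$. For each level edge $E$, with end facets $u,u'$, put
\[
\eta_E=\sgn(x_{u'})\,d\psi(x_u).
\]
The facets $u,u'$ are not adjacent, so $x_u$ and $x_{u'}$ have no common zero. Hence $\eta_E$ is a smooth closed form on $M$, supported near $\{x_u=0\}$.

If $R$ is a level surface for $E$, then $\theta_R-\eta_E|_R$ is the differential of
\[
\sgn(x_{u'})\big(\sgn(x_u)\,y-\psi(x_u)\big).
\]
This function is smooth on $R$, because near $\{x_{u'}=0\}$ it equals $-\sgn(x_u)\sgn(x_{u'})(1-y)$.

If $R$ is a level surface for a different edge, then $\eta_E|_R$ is exact. To see this, suppose first that $x_{u'}$ has no zero on $R$. Then its sign is constant, and $\pm\psi(x_u)$ is a primitive. Suppose instead that $x_{u'}$ has a zero on $R$. Then $x_u$ has none, by Lemma \ref{lem:ends} and the fact that $v$ and $v'$ in \eqref{eqn:links} are adjacent to all the other facets in their row. In that case $\eta_E|_R=0$.

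Choose $z_\Lambda\in\C$ with $\nu_\Lambda(z_\Lambda)=1$. Start with $\beta=\sum_E z_{\Lambda(E)}\eta_E$, where the sum is over all level edges and $\Lambda(E)$ is the layer of $E$. Subtract an exact form supported near the crossing points so that $\beta$ vanishes near each of them. By the preceding two paragraphs, on each level surface $R$ of a layer $\Lambda$ we have
\[
\theta_R-\nu_\Lambda\circ\beta|_R=dg_R
\]
for some smooth function $g_R$. Near a crossing point on $R$, we have $g_R=\pm y+\text{constant}$, which is the restriction of a function pulled back from $X$. Extend $g_R$ to a function on $M$ that is supported near $R$ and is pulled back from $X$ near the crossing points. Adding the forms $z_\Lambda\,dg_R$, which have disjoint supports, gives the required $\beta$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:consequences}}

We now assemble the results of Sections \ref{sec:background}--\ref{sec:form}.

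\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the closed form
\[
\alpha=f^*\alpha_1+s\beta .
\]
We claim that for small $s>0$ its only singular points are the central points and the crossing points. By compactness, it suffices to show that each $\xi\in M$ has a neighborhood on which this holds for all sufficiently small $s>0$. There are four cases.

If $\xi$ is not a central point, a crossing point, or a point of a level surface, then $f^*\alpha_1$ has rank $2$ at $\xi$ by Lemma \ref{lem:pullback}. Having rank $2$ is an open condition.

If $\xi$ is a central point, then $f$ is a local diffeomorphism and $\beta=0$ near $\xi$. So $\alpha=d(z_1^4+z_2^4)$ there.

Suppose that $\xi$ lies on a level surface $R$ of the layer $\Lambda$ and is not a crossing point. Complete $\nu_\Lambda$ to real-linear coordinates on $\C$, and write a local primitive of $f^*\alpha_1$ as $(\tau,\nu)$. By Proposition \ref{prop:onX}(3), $d\tau$ is nonzero on the lift of $\partial$, which spans the kernel of $\theta_R$. So $d\tau\wedge\theta_R\neq0$ on $T_\xi R$. By Lemma \ref{lem:pullback} and Proposition \ref{prop:beta}(3), Lemma \ref{lem:bott} applies.

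Finally, let $\xi$ be a crossing point. Near $\xi$ we have $\alpha=f^*(\alpha_1+s\bar\beta)$ for a closed form $\bar\beta$. On a fixed neighborhood of $f(\xi)$, and for small $s>0$, the form $\alpha_1+s\bar\beta$ has rank $2$. So does its restriction to each of the two strips through $f(\xi)$. For a non-level strip this follows from Proposition \ref{prop:onX}(2). For a level strip, the wedge of the two components of the restriction is $\pm s\,d\tau\wedge dy+O(s^2)$, which is nonzero. As in Lemma \ref{lem:pullback}, it follows that $\alpha$ has rank $2$ on a fixed punctured neighborhood of $\xi$. This proves the claim.

Fix such an $s$. At a crossing point, let $x_v,x_{v'}$ and $x_u,x_{u'}$ be the vanishing coordinates of the two layers. Put $z_1=x_v+ix_{v'}$ and $z_2=x_u+ix_{u'}$. By \eqref{eqn:local}, the four coordinates of $f$ are nonzero multiples of $\im z_1^2$, $\re z_1^2$, $\im z_2^2$ and $\re z_2^2$, up to terms of order three. The two strips are the coordinate planes on which the first two, or the last two, of these coordinates vanish. Since $\alpha_1+s\bar\beta$ has rank $2$ on both planes, a primitive of $\alpha$ has the form in Lemma \ref{lem:node}(b).

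Apply Lemma \ref{lem:node} at all central points and crossing points. We obtain a closed form on $M$ whose singular points are all nodes. Lemma \ref{lem:tischler} gives an achiral Lefschetz fibration $M\to T^2$ with connected fibers, and $M$ is diffeomorphic to $\Hy^4/[W,W]$ by Proposition \ref{prop:diffeo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:consequences}]
Let $M'$ be a connected common finite cover of the given manifold and of $M$. The critical points of $M'\to M\to T^2$ are nodes. Lift this map to the finite cover of $T^2$ corresponding to the image of $\pi_1(M')$, and call the result $F$. By \eqref{eqn:exact}, its regular fiber $S$ is connected and the sequence in (2) is exact. Each node raises the Euler characteristic of its fiber by one, and $\chi(T^2)=0$. So there are $\chi(M')$ nodes, which proves (1).

The $\Z^2$-cover of $M'$ maps properly to $\R^2$ with infinitely many nodes. It is therefore homotopy equivalent to $S$ with infinitely many $2$-cells attached, so its second Betti number is infinite. This cover is aspherical, so its fundamental group is not finitely presented. This proves (2).

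Since $F$ is surjective on fundamental groups, $F^*H^1(T^2;\Z)$ is a direct summand of $H^1(M';\Z)$. Each primitive class in it is represented by the composition of $F$ with a linear projection $T^2\to S^1$. A nonzero real-linear function of $z_1^2+z_2^2$ is a nondegenerate quadratic form of index $2$. So this composition is a perfect Morse function whose critical points are the nodes of $F$. This proves (3).
\end{proof}

\begin{rem}
Counting nodes gives a check on the construction. Each copy of the $120$-cell has $100$ vertices that are crossing points, and each of these is shared by $16$ copies. One quarter of the copies contain a central point, which splits into nine nodes. So there are $100/16+9/4=17/2$ nodes per copy. This agrees with the orbifold Euler characteristic of the right-angled $120$-cell, which is
\[
1-\frac{120}{2}+\frac{720}{4}-\frac{1200}{8}+\frac{600}{16}=\frac{17}{2}.
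\]
\end{rem}

\appendix
\section{Appendix: identifying the manifold}\label{appendix}

\begin{proof}[Proof of Proposition \ref{prop:diffeo}]
Let $P\subset M$ be the set on which every $x_u\ge0$. By Lemma \ref{lem:coords}, it is a smooth manifold with corners, with facets $P_u=P\cap\{x_u=0\}$. Changing the signs of $x_u$ and of $t_\Lambda$, for $u\in\Lambda$, is a diffeomorphism of $M$. Hence $M$ is glued from $2^{120}$ copies of $P$ by the rule in Section \ref{sec:120}.

By \eqref{eqn:M}, the projection $P\to D\times D$ is a homeomorphism. It carries $P_u$ to the part of a facet of $D\times D$ on which $h_u$ is maximal in its layer. Since the $h_u$ are affine, these sets and their intersections are convex polytopes. So every nonempty intersection of facets of $P$ is a ball, and in particular contains a vertex of $P$.

We list the vertices, using the description of the graphs in Section \ref{sec:cover}. For each of the $50$ pairs $(m,n)$ with $m+n$ odd, there are five vertices on black graphs. Each lies on the facets $r_{m,n-1}$ and $r_{m,n+1}$, and on one of the following pairs:
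\begin{itemize}
\item $c_m,\ c_{m+1}$, at a vertex of an inner pentagon;
\item $c_m,\ r_{m-1,n}$, at a vertex of an outer pentagon;
\item $c_{m+1},\ r_{m+1,n}$, where a spoke crosses an outer pentagon;
\item $w_{m,n},\ r_{m-1,n}$ or $w_{m,n},\ r_{m+1,n}$, at the outer end of a spoke.
\end{itemize}
By symmetry there are $250$ more vertices on white graphs. The remaining vertices are the $100$ vertices of $D\times D$. The one at $(I_m\cap I_{m+1})\times(I_n\cap I_{n+1})$ lies on the four facets of type $r$ or $w$ indexed by $\{m,m+1\}\times\{n,n+1\}$. By \eqref{eqn:adj}, we have found $600$ distinct sets of four pairwise adjacent facets. These are therefore all the vertices of the $120$-cell, and $P$ has the same face poset as the $120$-cell.

Choose a smooth triangulation of $P$ in which the faces are subcomplexes. The proper faces are PL balls, as they are topological balls of dimension at most three. The interior of $P$ projects diffeomorphically to the interior of $D\times D$, where
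\[
\prod_{u\in V}x_u^2=\prod_m\big(1-\re(\zeta^{-m}b)\big)\prod_n\big(1-\re(\zeta^{-n}p)\big).
\]
The right side is strictly log-concave, so its superlevel sets at small positive values are smooth convex balls. By the left side, such a superlevel set is $P$ with its corners rounded. So $P$ is a PL ball as well.

Coning over faces in order of increasing dimension now gives a face-preserving PL homeomorphism from $P$ to the $120$-cell. It extends to a PL homeomorphism $M\to\Hy^4/[W,W]$. A PL $4$-manifold has a unique compatible smooth structure up to diffeomorphism \cite{Cerf,HM}, which completes the proof.
\end{proof}

\end{document}
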